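\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\rec}{{\rm rec}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\qed}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}: }

\begin{document}
\title{\bf Langlands Base Change for Symmetric Powers to Arbitrary Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
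\maketitle

\begin{abstract}
Let $f$ be a holomorphic newform of weight at least $2$ without CM. We prove that every symmetric power of $f$ has a cuspidal base change to every number field $K$, whatever its signature. We also prove that the tensor product of $f$ with any cusp form on $\GL(n)$ over $K$ is automorphic.
\end{abstract}

\section{Introduction}

Langlands lifted automorphic forms on $\GL(2)$ along towers of cyclic extensions (cf. [L]), and Hida and Maeda reached non-solvable cases through congruences (cf. [HM]). Dieulefait carried out their plan in [D1], for newforms of odd level and totally real Galois fields in which certain small primes split. In [D2] he treated all newforms and all totally real fields. Clozel, Newton and Thorne, building on [NT], lifted all symmetric powers of a newform to all totally real fields (cf. [CNT]). For five real quadratic base fields, see [DG]. These proofs use modularity lifting theorems, and they do not reach beyond solvable extensions of totally real fields. We remove the condition on the field, for all symmetric powers.

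\begin{teo}\label{main}
Let $f$ be a holomorphic newform of weight at least $2$ and any level $N$, without CM, and let $\pi$ be its unitary automorphic representation. Let $K$ be any number field and $m\geq1$. Then there is a cuspidal automorphic representation $\Pi$ of $\GL_{m+1}(\A_K)$ such that, for every place $w\mid v$ of $K$, the Langlands parameter $\rec(\Pi_w)$ is the restriction to $K_w$ of $\Sym^m\rec(\pi_v)$.
\end{teo}

For CM forms the lifts exist by quadratic automorphic induction. We deduce Theorem \ref{main} from the following result.

\begin{teo}\label{tensor}
Let $f$ and $K$ be as above, and let $\sigma$ be any unitary cuspidal representation of $\GL_n(\A_K)$. Then there is an isobaric sum $\pi\boxtimes\sigma$ of unitary cuspidal representations over $K$ with parameter $\rec(\pi_v)|_{K_w}\otimes\rec(\sigma_w)$ at every finite $w\nmid2N$. At the infinite places the same holds after restriction to $\C^\times$.
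\end{teo}

The last section contains two corollaries.

\medskip\noindent
Remark: Langlands' conjecture concerns every cusp form over every base field, and we do not prove it. Our argument starts from the totally real case, which for us comes from [D2]. In particular, we do not treat Maass forms.

\medskip
The space used in Section 3 is that of Jacquet and Rallis [JR]. Induction on its dimension by partial Fourier transforms is due to W. Zhang [Z1], following Jacquet [J1], and the Weil representation on it is exploited in [Z2] and [BP]. The use of highly ramified twists follows [CKPS], the $p$-adic stationary phase is that of [He], and the cuspidality argument is close to [Ra2].

\head{Notation} $S$ is the set of primes dividing $2N$, and also the set of places above them in any number field. The central character of $\pi$ is $\omega$. All $\pi_v$ are tempered (Deligne). Under the $\ell$-adic representation of $f$, every open subgroup has Zariski dense projective image (cf. [Ri]).

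We let $\pi'$ be $\pi$ with its components at $S$ replaced by $\omega_v\boxplus1$. For an \'etale algebra $E$ over $\Q_v$ or $\Q$, the representation $\pi'_E$ is defined by local base change. Characters are composed with norm maps without comment. Schwartz--Bruhat spaces are denoted by $\cS$.

\head{Definitions} A completed $L$-function is {\it nice} if it is entire, is bounded in vertical strips, and satisfies the expected functional equation. A meromorphic function is {\it tame} if on each vertical strip it is bounded outside a compact set.

\section{General Description of the Proof}

{\it Fase Uno} treats $m=1$, by induction on the degree $n$ of $K$. Base change to $K$ amounts to a summation formula over $K^\times$. We add up these sums over all algebras $\Q[T]/(P)$ of degree $n$. By the inductive hypothesis, the total is invariant under a Fourier transform that moves $P$. We choose a test function whose transform only sees polynomials with real roots, where [D2] applies.

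{\it Fase Dos} works over a totally imaginary field. It unfolds the same total into a product of two Kuznetsov formulas for $\GL_n$, weighted by triple product $L$-functions. This gives their functional equations, and Theorem \ref{tensor}. {\it Fase Final} extracts the symmetric powers and deals with the places in $S$. We now collect the common tools.

\begin{teo}[{[CPS], [CKPS]}]\label{conv}
Let $\Pi$ be an irreducible admissible representation of $\GL_n(\A_K)$ with automorphic central character, whose $L$-function converges in a half-plane. Let $\eta$ be a Hecke character. Suppose that $L(s,\Pi\times\tau\eta)$ is nice for every cuspidal $\tau$ of degree less than $n$ that is unramified at $S$. Then $\Pi$ agrees outside $S$ with an automorphic representation.
\end{teo}

\begin{lema}\label{growth}
Let $\Lambda$ be entire, a quotient of tame functions, and bounded on each vertical line far enough to the right or left. Then $\Lambda$ is bounded in vertical strips.
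\end{lema}
\pf On a strip of width $w$ centred at $0$, write $\Lambda=Z/D$ with $Z,D$ bounded and holomorphic. By the Poisson--Jensen inequality, $\int\log^-|D(x+iy)|e^{-4\pi|y|/w}dy$ is bounded uniformly for $|x|\leq w/4$. Subharmonicity gives $\log^+|\Lambda(x+iy)|=O(e^{4\pi|y|/w})$ for $|x|\leq w/5$. Since $w$ is arbitrary, Phragm\'en--Lindel\"of applies.\qed

\head{Summation formulas} Over the base field in use, fix a non-trivial character $\psi_0$ of the adele classes, unramified at $S$. Put
\[\psi(x)=\psi_0(t^2x),\qquad t=(2N)^{-r}.\]
By ``$t$ large'' we mean that $r$ is large. On algebras we use $\psi\circ\Tr$, and additive measures are self-dual.

For a local \'etale algebra $E$, let $\mathcal K(E)$ be the smooth Kirillov model of $\pi'_E$, and let $H$ be the action on it of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. With $\cM(W,\chi)=\int_{E^\times}W(y)\chi(y)d^\times y$, we have
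\begin{equation}\label{lfe}
\cM(HW,\omega^{-1}\chi^{-1})=\gamma(1/2,\pi'_E\otimes\chi,\psi)\,\cM(W,\chi).
\end{equation}
Call $W\in C_c^\infty(E^\times)$ {\it $B$-ramified} if $\cM(W,\chi)=0$ unless $\chi$ has conductor exponent at least $B$ on every field factor of $E$. By stability ([JL], Proposition 3.8), generic representations with the same central character give the same operator $H$ on $B$-ramified functions, once $B$ is large in terms of $E$ and their conductors. Consider two statements.

\begin{itemize}
\item[$(C_n)$] For each number field $K$ of degree at most $n$, some cuspidal representation agrees with $\pi'_K$ outside $S$. Its conductor at $S$ is bounded independently of $K$.
\item[$(V_n)$] There is a $B$ such that
$\sum_{y\in E^\times}W(y)=\sum_{y\in E^\times}HW(y)$
for every \'etale $\Q$-algebra $E$ of degree at most $n$ and every Kirillov vector $W=\otimes W_v$ of $\pi'_E$ that is $B$-ramified at $S$.
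\end{itemize}

The first implies the second. If $E$ is a field, stability shows that the two sums are the values of a cusp form at $1$ and at the Weyl element. A product of fields is treated one factor at a time. For totally real fields and algebras, both statements hold by [D2] and local-global compatibility.

\head{Packets} Let $k$ be a completion at $S$. A family of functions on $k^d$, indexed by $t$, is a {\it packet} with centre $x_0$ and frequency $\xi$ if for large $t$ it equals
\[\kappa_t\,\psi(\xi\cdot x)\,\phi(t(x-x_0)),\]
where $\kappa_t$ is a constant and $\phi\in\cS(k^d)$ does not depend on $t$.

\begin{lema}\label{packet}
Packets are preserved by:
\begin{enumerate}
\item analytic changes of coordinates near the centre, the frequency transforming as a covector;
\item multiplication by a function that is constant near the centre;
\item partial Fourier transforms with kernel $\psi(\pm x'\cdot y')$, which replace $(x_0',\xi')$ by $(\mp\xi',\pm x_0')$;
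\item integration over variables of frequency zero.
\end{enumerate}
A packet on an \'etale algebra with invertible centre and invertible frequency is $B$-ramified for large $t$, uniformly in any further variables of the packet.
\end{lema}
\pf For (1), write the new variable as $x_1+h/t$, with $h$ bounded, and use Taylor's formula. The quadratic part of the phase is $\psi_0$ of a fixed quadratic form in $h$, and it joins $\phi$. The higher terms disappear for large $t$. Items (2) to (4) are direct. For the last assertion, a character of conductor less than $B$ on one factor is eventually constant on the support in that direction. The integral in that direction is then a value of $\hat\phi$ at a point tending to infinity, so it vanishes.\qed

\section{{\it Fase Uno}}

\begin{prop}\label{bc}
$(C_n)$ holds for every $n$.
\end{prop}

\head{Rational functions} Let $Z_n$ be the variety of fractions $R=Q/P$ in lowest terms, with $P$ monic of degree $n$ and $\deg Q<n$. Write $R=\sum m_jT^{-j-1}$, and let $\Delta=\det(m_{i+j})_{0\leq i,j<n}$. Up to sign, $\Delta$ is the resultant of $P$ and $Q$.

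If $P$ is separable over $k$, put $E_P=k[\theta]/(P(\theta))$. Then $R=\Tr(y/(T-\theta))$ for a unique $y\in E_P^\times$. We write $R=(P,y)$, and call $h(P,\cdot)$ a {\it fibre} of a function $h$ on $Z_n(k)$.

If $c=m_0\neq0$, then
\[R=\frac{c}{T-a-R'},\qquad R'\in Z_{n-1},\qquad \Delta(R)=c^n\Delta(R').\]
This identifies $\{c\neq0\}$ with $k^\times\times k\times Z_{n-1}(k)$. Iterating gives coordinates $(c_n,a_n,\dots,c_{j+1},a_{j+1},R_j)$. Let $Z_n^\circ$ be the open set where they exist for all $j$ and every $R_j$ has separable denominator.

Over a local field, let $A_j$ be the Fourier transform in $a_j$, and let $H_j$ be $H$ applied to the fibres in the variable $R_j$. We write $H=H_n$ and
\[\cF=A_1H_1A_2H_2\cdots A_{n-1}H_{n-1}A_n.\]

\head{Orbital functions} Over a completion $k$ of a number field, $\pi'_k$ is attached to a unitary character $\mu$ of $C^\times$, for a quadratic algebra $C$. If $k=\R$ we take $C=\C$. Otherwise we take $C=k\times k$ (the {\it split case}).

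Let $V$ be a non-degenerate Hermitian $C$-module of rank $n$, with a chosen basis. Let $U$ be its unitary group and $\fh$ the space of self-adjoint endomorphisms. In the split case, $V=k^n\oplus(k^n)^*$, $U=\GL_n(k)$ and $\fh=M_n(k)$.

A pair $(X,u)\in\fh\times V$ is regular if $\delta(X,u)=\det(u,Xu,\dots,X^{n-1}u)$ lies in $C^\times$. It then gives $R=\langle(T-X)^{-1}u,u\rangle\in Z_n(k)$. The Gram matrix of the $X^iu$ is $(m_{i+j})$. Hence every $R$ comes from exactly one $V$ and one $U$-orbit, and that orbit is free. For $\Phi\in\cS(\fh\times V)$ define the {\it orbital function}
\[O_\Phi(R)=|\Delta(R)|^{1/2}\int_U\Phi(gXg^{-1},gu)\,\mu(\delta(gXg^{-1},gu))\,dg,\]
with value $0$ if $R$ does not come from $V$.

At unramified places we give $\GL_n(\cO)$ volume $1$. The characteristic function of the integral points then gives the {\it basic function}. Let $F_V$ and $F_\fh$ be the partial Fourier transforms for the pairings $\Tr_{C/k}\langle u,u'\rangle$ and $\Tr(XY)$.

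\begin{lema}\label{orb}
(a) $O_\Phi$ is continuous. For some $d$ depending only on $n$, the function $|\Delta|^dO_\Phi$ is bounded and decreases rapidly in the coefficients of $P,Q$. Its support is bounded if $k$ is $p$-adic. The basic function is supported on integral points, is at most $|\Delta|^{-d}$ in absolute value, and is $1$ at those with unit $\Delta$. For $p$-adic $k$, every element of $C_c^\infty(Z_n(k))$ is orbital.

(b) The fibres of $O_\Phi$ lie in $\mathcal K(E_P)$, and $HO_\Phi=\gamma_VO_{F_V\Phi}$, where $\gamma_V$ is the Weil index. If $P$ is integral with unit discriminant, the basic function has the normalized spherical vector as its fibre. For $p$-adic $k$, the set of possible fibres at $P$ is stable under $E_P^\times$.

(c) For fixed $c\neq0$ we have $O_\Phi(c,a,\cdot)=O_{\Phi_c(a,\cdot)}$, for some $V'$ of rank $n-1$ and some $\Phi_c\in\cS(k\times\fh'\times V')$. For the basic function and a unit $c$, we can take for $\Phi_c$ the characteristic function of the integral points.

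(d) $\cF O_\Phi=\kappa_VO_{F_\fh\Phi}$, with a constant $\kappa_V\neq0$. So $H$ and $\cF$ commute on orbital functions. Both fix the basic function.
\end{lema}
\pf (a) The regular pairs form a principal $U$-bundle over an open and closed subset of $Z_n(k)$. This gives the last assertion, and continuity follows once we have the bound. Suppose a point of the orbit has norm at most $r\geq1$. Then $M=(u,Xu,\dots)$ and $\Delta M^{-1}$ have norm $\ll r^{O(1)}$, and so do $P$ and $Q$. Since $M$ determines the point, these points have volume $\ll r^{O(1)}|\Delta|^{-O(1)}$. This gives the bound, uniformly in Schwartz seminorms. The basic function is a sum of terms of modulus $|\Delta|^{1/2}$ over lattices lying between two lattices of relative index $|\Delta|^{-1}$. There are at most $|\Delta|^{-n}$ of them.

(b) The $X$ with characteristic polynomial $P$ form finitely many closed orbits. Given one such $X$, identify $V$ with $C\otimes E_P$, with form $\Tr(\epsilon z\bar z')$ for some $\epsilon\in E_P^\times$. The stabilizer $U_X$ is the norm-one group, and $(X,z)$ has $y=\epsilon z\bar z$. Also $\delta(X,z)/\delta(X,1)$ is the norm of $z$ to $C$. So the orbit contributes a constant times
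\begin{equation}\label{fibre}
\int_{U/U_X}W_{\phi_g}(y)\mu(\det g)\,dg,\qquad
W_\phi(y)=|y|^{1/2}\int_{\epsilon z\bar z=y}\phi(z)\mu(z).
\end{equation}
Here $\phi_g(z)=\Phi(gXg^{-1},gz)$, which decreases rapidly along the orbit. By [JL], \S\S1, 3, 5 and 6, the map $\phi\mapsto W_\phi$ is continuous into $\mathcal K(E_P)$. It intertwines the Weil representation, in which the Weyl element acts by $\gamma_VF_V$. This proves the first assertion.

In the unramified case the integral $X$ form a single $\GL_n(\cO)$-orbit, and we get $W_\phi$ for the standard $\phi$. For $p$-adic $k$ every $W_\phi$ is a fibre, as one sees by supporting $\Phi$ on a small slice of $U\to U/U_X$. Translates of the $W_\phi$ are again of this form.

(c) We may assume that $\langle u_c,u_c\rangle=c$ for some $u_c$. Let $V'=u_c^\perp$, with the form divided by $c$. Write $Xu_c=au_c+u'$, and let $X'$ be the compression of $X$ to $V'$. This identifies $\fh$ with $k\times\fh'\times V'$. By the Schur complement formula, $(X,u_c)$ gives $c/(T-a-R')$, where $R'$ comes from $(X',u')$. Moreover, $\delta(X,u_c)/\delta(X',u')$ is constant. Choose $g_u\in U$ of polynomial growth with $g_uu_c=u$. Then we can take
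\[\Phi_c(X)={\rm const}\int_{\langle u,u\rangle=c}\Phi(g_uXg_u^{-1},u)\,\mu(\det g_u)\,du.\]
For a unit $c$, the integral $u$ form one $\GL_n(\cO)$-orbit. The constant is fixed by the value $1$ in (a).

(d) The map $\Phi\mapsto\Phi_c$ commutes with $F_\fh$, and in the coordinates of (c) we have $F_\fh=F_{\fh'}F_{V'}A_n$. In the split case $\gamma_{V'}=1$, and induction gives $\kappa_V=1$.

In the real case, write $\varepsilon(V)$ for the sign of the Gram determinant. Then $\gamma_{V'}$ is a constant times $\varepsilon(V')$, and $\varepsilon(V')={\rm sgn}(c)^n\varepsilon(V)$. Assume by induction that $\kappa_{V'}$ is a constant times $\varepsilon(V')^{n-2}$. Then $\gamma_{V'}\kappa_{V'}$ is a constant times $\varepsilon(V)^{n-1}$, which does not depend on $c$.\qed

\head{The places in $S$} Call a function on $Z_n(\Q_v)$ {\it $B$-regular} if it lies in $C_c^\infty(Z_n^\circ(\Q_v))$ and its fibres in every variable $R_j$ are $B$-ramified. Its {\it chain} consists of the function itself and of those obtained by applying $A_n,H_{n-1},\dots,A_1$ in turn.

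\begin{lema}\label{atS}
Let $v\in S$, and let $E$ be \'etale of degree $n$ over $\Q_v$. There is a non-zero packet $h$, supported where $E_P\cong E$, with the following property. For any $B$ and all large $t$, the chains of $h$ and of $Hh$ consist of $B$-regular functions.
\end{lema}
\pf Put $\mathcal GW(y)=|y|^{1/2}\int W(x)|x|^{-1/2}\psi(\Tr\,xy)\,dx$ and $\iota W(y)=W(1/y)$. By (\ref{lfe}) and Tate's local functional equation, $H=\mathcal G\,\omega^{-1}\iota\,\mathcal G$ on sufficiently ramified functions. So each operator is a product of birational changes of coordinates and of operations (2) and (3) of Lemma \ref{packet}. Each of these acts birationally on pairs (centre, frequency).

At each of the finitely many stages, the requirements hold on a non-empty Zariski open set of pairs. So they all hold for a generic initial pair. The pairs with $E_P\cong E$ form a non-empty $v$-adic open set, which is Zariski dense.\qed

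\head{The real place} For a generator $\theta$ of an algebra, let $P_\theta$ be its characteristic polynomial.

\begin{lema}\label{real}
Let $E$ be \'etale of degree $n\geq3$ over $\R$. Let $\chi$ be a character of $E^\times$ with $|\chi|=|\cdot|^e$ and $|e|<1/2$. Then there is an orbital function $h$ such that:
\begin{enumerate}
\item $\cF h$ vanishes unless $P$ has $n$ distinct real roots;
\item $\cM(h(P_\theta,\cdot),\chi)\neq0$ on a non-empty open set of generators $\theta\in E$.
\end{enumerate}
\end{lema}
\pf Write $E=E_1\times E_2$ with $E_1$ a field. Choose $P_i$ defining $E_i$, with the roots of $P_1P_2$ close to real numbers that are not all equal. The real $n$-tuples with the same first two power sums as these roots form a sphere of dimension $n-2\geq1$. Pick one with distinct entries, none a root of $P_2$, and let $P^*$ be the monic polynomial with these roots. Then $Q_2=P_1P_2-P^*$ is prime to $P_2$, and its degree is at most $n-3<\deg P_2$.

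Let $(Y_i,u_i)$ be regular pairs on spaces $V_i$ giving $1/P_1$ and $Q_2/P_2$. Put $V=V_1\oplus V_2$ and $u^*=\langle\cdot,u\rangle$. Let $\mathcal C\subset\fh$ be the open cone of elements with $n$ distinct real eigenvalues. It contains $Y_1\oplus Y_2+u_2u_1^*+u_1u_2^*$, whose characteristic polynomial is $P^*$.

Add a scalar to $Y_2$ to get an invertible $X_2$, and put $b=X_2u_2$. For small $\epsilon\neq0$, the element $X=\epsilon Y_1\oplus X_2$ generates an algebra isomorphic to $E$. Let $\theta\in E$ correspond to it. The equation $X_2M-\epsilon MY_1=bu_1^*$ has a solution $M:V_1\to V_2$ close to $u_2u_1^*$. Therefore
\[Y=Y_1\oplus Y_2+M+M^*\in\mathcal C,\qquad [X,Y]=bu_1^*-u_1b^*.\]

Consider the tempered distribution $\mathcal T(\Phi)=\cM(O_\Phi(P_\theta,\cdot),\chi)$. Near $(X,u_1)$, use as coordinates $\theta'\in E$, a slice of $U/U_X$, and $z\in V\cong\C\otimes E=\C^n$. By (\ref{fibre}), $\mathcal T$ is there a nowhere vanishing smooth function times
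\[\delta_\theta(\theta')\prod_i\xi_i(z_i),\]
where $\delta_\theta$ is the Dirac measure and $\xi_i$ is a character of modulus $|z_i|^{2e-1}$.

The coordinates of $u_1$ in $V_1$ are all non-zero, so those $\xi_i$ are smooth at our point. The remaining product is homogeneous. Since $-2<2e-1<0$, each $\hat\xi_i$ is a non-zero multiple of a character, so the Fourier transform of this product has full support. By [Ho], Theorems 8.1.8 and 8.2.4, the wave front set of $\mathcal T$ at $(X,u_1)$ contains every non-zero conormal vector to $U\cdot(\{X\}\times V_1)$.

The tangent vectors to this manifold are $([A,X],Au_1+u')$, with $A\in{\rm Lie}\,U$ and $u'\in V_1$. If the second entry vanishes, then $Au_1\perp b$, so $\Tr(Y[A,X])=\Tr(A[X,Y])=0$. Hence some conormal vector has first entry $Y$. By [Ho], Lemma 8.1.7, the Fourier transform of $\mathcal T$ does not vanish on the open cone $\mathcal C\times V$. So $\mathcal T(\Phi)\neq0$ for some $\Phi$ with $F_\fh\Phi$ supported in that cone. Take $h=O_\Phi$, and use Lemma \ref{orb}(d) and continuity in $\theta$.\qed

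\head{The global argument} Consider products $h=\otimes h_v$ of orbital functions, almost all of them basic. By Lemma \ref{orb}(a) and the product formula, $\Theta(h)=\sum_{R\in Z_n(\Q)}h(R)$ converges absolutely.

\begin{lema}\label{poisson}
Assume $(V_{n-1})$ with constant $B$. If the chains of $h_v$ for $v\in S$ are $B$-regular, then $\Theta(h)=\Theta(\cF h)$.
\end{lema}
\pf Only points of $Z_n^\circ$ contribute at any stage. Fix $c\in\Q^\times$. By Lemma \ref{orb}(c), we can apply Poisson summation in $a$, then $(V_{n-1})$ for each denominator of $R'$, then induction on $n$. This gives
\[\sum_{a,R'}h=\sum_{a,R'}A_nh=\sum_{a,R'}H_{n-1}A_nh=\sum_{a,R'}\cF h,\]
where all functions are evaluated at $(c,a,R')$. Each sum converges absolutely by Lemma \ref{orb}(a). Now sum over $c$.\qed

\noindent{\bf Proof of Proposition \ref{bc}}: For $n\leq2$ use [L]. Let $n\geq3$, assume $(C_{n-1})$, and let $K$ have degree $n$. Choose $B$ that works for $(V_{n-1})$ and for the totally real algebras of degree $n$.

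For $v\in S$ take $h_v$ from Lemma \ref{atS}, with $E=K\otimes\Q_v$ and $t$ large. On some open set of generators $\theta$, the fibre $W_v=h_v(P_\theta,\cdot)$ is a fixed non-zero function, supported on one coset of the unit group. Choose a character $\eta_v$ of the units occurring in its Mellin transform. Let $\mathcal X$ be the set of unitary Hecke characters of $K$ that restrict to these $\eta_v$. For $\chi\in\mathcal X$, the function $\cM(W_v,\chi_v|\cdot|^s)$ has no zeros.

Fix $\chi\in\mathcal X$ and $s_0$ with $|{\rm Re}\,s_0|<1/2$. Take $h_\infty$ from Lemma \ref{real} for $\chi_\infty|\cdot|^{s_0}$. Choose $\theta\in K$ in the prescribed open sets at $S$ and $\infty$, and put $P=P_\theta$. At the remaining primes take the basic function, with finitely many exceptions. The exceptions include the primes where $\chi$ ramifies and those where $P$ is not integral with unit discriminant. There we choose $h_v$ whose fibre at $P$ is $\chi_v^{-1}$ on the units and $0$ elsewhere. Then
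\[\Theta(h)=\Theta(\cF h)=\Theta(H\cF h)=\Theta(\cF Hh)=\Theta(Hh).\]
The second equality holds because $\cF h$ only involves totally real algebras.

At one prime outside $S$, multiply $h$ by the characteristic function of a shrinking neighbourhood of $P$. Dominated convergence gives $\sum W(y)=\sum HW(y)$, where $W=h(P,\cdot)$ and $y$ runs over $K^\times$. By Lemma \ref{orb}(b), the same holds for the translates of $W$ by ideles trivial at $S$ and $\infty$. These are dense in the idele class group. So for every idele $x$,
\[\sum_{y\in K^\times}W(xy)=\omega(x)\sum_{y\in K^\times}HW(y/x).\]

Both sides therefore decrease rapidly as $|x|\to0$ and as $|x|\to\infty$. Hence $\prod_v\cM(W_v,\chi_v|\cdot|^s)$ is entire and bounded in strips, and it equals the dual integral. Using (\ref{lfe}), we see that $\Lambda(s,\chi)=L(1/2+s,\pi'_K\otimes\chi)$ is a quotient of tame functions and satisfies its functional equation. It is holomorphic at $s_0$, by the choice of $h_\infty$ and temperedness.

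As $s_0$ is arbitrary, poles can only lie on ${\rm Re}\,s=\pm1/2$. They are symmetric under $s\mapsto-\bar s$. At most four unitary Hecke characters $\chi$ can give a pole at $s=1/2$. Indeed, let $a_{\mathfrak p}$ be the Hecke eigenvalues, so that $|a_{\mathfrak p}|\leq2$. Five such characters would give, by Cauchy--Schwarz and as $x\to1^+$,
\[(5+o(1))\log\frac1{x-1}\le{\rm Re}\sum_{\mathfrak p}\frac{a_{\mathfrak p}\sum_j\chi_j(\mathfrak p)}{{\rm N}\mathfrak p^{x}}\le(2\sqrt5+o(1))\log\frac1{x-1}.\]
The conductors of the $\eta_v$ tend to infinity with $t$. So five suitable values of $t$ give five disjoint sets $\mathcal X$, each stable under twists by $|\cdot|^{iu}$. One of them has no poles at all, and its $L$-functions are nice by Lemma \ref{growth}. There are finitely many algebras $K\otimes\Q_v$, so the $\eta_v$ can be taken from a finite list independent of $K$.

Theorem \ref{conv} gives an automorphic $\Pi$ that agrees with $\pi'_K$ outside $S$. If $\Pi$ were not cuspidal, it would come from two Hecke characters. They would be unitary by temperedness. By the infinity type, they would be algebraic up to a power of $|\cdot|^{1/2}$. The Galois representation of $f$ would then be reducible over $K$, which is false.

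Finally, compare the two functional equations for one $\chi\in\mathcal X$. The products over $S$ of the $\gamma$-factors of $\Pi\otimes\chi$ and of $\pi'_K\otimes\chi$ agree. Their growth as ${\rm Re}\,s\to\infty$ determines the conductor at $S$ up to a bounded factor. So the conductor of $\Pi\otimes\chi$ at $S$ is bounded independently of $K$, and so is that of $\Pi$.\qed

\section{{\it Fase Dos}}

The base field is now a totally imaginary field $F$, with adele ring $\A$. Each local component of $\pi'_F$ is a unitary principal series $\mu_{1,v}\boxplus\mu_{2,v}$. The characters $\mu_i=\prod_v\mu_{i,v}$ of $\A^\times$ need not be trivial on $F^\times$, but $\mu_1\mu_2=\omega$ is.

Let $G=\GL_n$. Let $Y_n$ be the variety of $z=(g,g',u_1,u_2)$, with $g,g'\in G$ and column vectors $u_i$. An element $x=(x_1,x_2)\in G\times G$ acts by
\[z\cdot x=(x_1^\top gx_2,\ x_1^\top g'x_2,\ x_1^\top u_1,\ x_2^\top u_2).\]
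Define $Y_n^\vee$ in the same way, with vectors $p_i\mapsto x_i^{-1}p_i$. The Fourier transform with kernel $\psi(p_1\cdot u_1+p_2\cdot u_2)$ takes $\Phi\in\cS(Y_n)$ to $\hat\Phi\in\cS(Y_n^\vee)$.

Put $\Delta_1=\delta(gg'^{-1},u_1)$ and $\Delta_2=\delta(g^\top g'^{-\top},u_2)$. On $Y_n^\vee$ we evaluate these at $u_1=g'p_2$ and $u_2=g'^\top p_1$. Then $\Delta_i(z\cdot x)=\Delta_i(z)\det x_i$. Call $z$ {\it regular} if $\Delta_1\Delta_2\neq0$ and $gg'^{-1}$ has distinct eigenvalues. Define
\[\Theta(\Phi)=\sum_z\mu_1(\Delta_1(z))\mu_2(\Delta_2(z))\int_{G(\A)^2}\Phi(z\cdot x)\,\nu^\pm(x)\,dx,\]
\[\nu^\pm(x)=\mu_1(\det x_1)\mu_2(\det x_2)|\det x_1x_2|^{\pm1/2}.\]
The sum is over the regular rational orbits. The sign is $+$ on $Y_n$ and $-$ on $Y_n^\vee$.

\begin{lema}\label{vor}
Suppose that at each $v\in S$, both $\Phi_v$ and $\hat\Phi_v$ are packets with regular centres. Then $\Theta(\Phi)=\Theta(\hat\Phi)$ for large $t$, whatever the other components are.
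\end{lema}
\pf In the split case of Section 3, put
\[\Psi(X,u,u^*)=\int_G\Phi(Xg',g',u,(u^*g')^\top)\,\mu_2(\det g')|\det g'|^{1/2}dg'.\]
Extended by zero to singular $X$, this is a Schwartz function. Taking representatives with $g'=1$ gives $\Theta(\Phi)=\sum_RO_\Psi(R)$ and $\Theta(\hat\Phi)=\sum_RO_{F_V\Psi}(R)$, where $R$ runs over $Z_n(F)$.

At $S$, the Mellin transforms of the fibres are built from Tate integrals in $u_1$. In that variable the centre and the frequency are invertible over $E_P$, by the two regularity assumptions. So the fibres are $B$-ramified for large $t$. Apply Lemma \ref{orb}(b) and $(V_{n[F:\Q]})$.\qed

\head{The test function at $S$} Let $k=F_v$ with $v\in S$. Let $L,L'$ be linear forms on $k[T]$ that kill the ideals generated by $T^n$ and $(T-1)^n$ respectively. Put
\[g_j=(L(T^{a+b}))_{0\leq a,b<j},\quad g'_j=(L'(T^{a+b}))_{0\leq a,b<j},\quad D_j(\lambda)=\det(\lambda g_j'-g_j).\]
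Call $(L,L')$ {\it generic} if, for $1\leq j\leq n$, the matrices $g_j,g_j'$ are invertible and $D_j$ is separable and prime to $D_{j+1}$.

In that case let $q_j,q_j'$ be the monic polynomials of degree $j$ orthogonal to all polynomials of lower degree, for $L$ and $L'$ respectively. Thus $q_n=T^n$ and $q'_n=(T-1)^n$. Let $J_j,J_j'$ be their companion matrices, with ones on the superdiagonal. Let $\zeta_j$ be the coefficient vector of $q_j-q_j'$, and $e_j$ the last basis vector of $k^j$. Then
\begin{equation}\label{moment}
J_jg_j=g_jJ_j^\top,\qquad J'_jg'_j=g'_jJ_j'^\top,\qquad J_j'-J_j=e_j\zeta_j^\top.
\end{equation}

\begin{lema}\label{hankel}
Generic pairs form a non-empty Zariski open set. For such a pair and $1\leq j\leq n$, the points $(g_j,g'_j,e_j,e_j)\in Y_j$ and $(g_j,g_j',-\zeta_j,-\zeta_j)\in Y_j^\vee$ are regular.
\end{lema}
\pf Take $L(T^a)=L'((T-1)^a)=r^{n-1-a}/(n-1-a)!$ for $a<n$, and let $r\to\infty$. By Heine's formula, the coefficient of $\lambda^i$ in $D_j$ is, up to sign,
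\[\frac{1}{i!(j-i)!}\,\big(L'^{\otimes i}\otimes L^{\otimes(j-i)}\big)\prod_{a<b}(T_a-T_b)^2.\]
This vanishes if $i>n$ or $j-i>n$. Otherwise it is asymptotic to
\[d_id_{j-i}\,r^{nj-i^2-(j-i)^2},\qquad d_i=\det\big(1/(n-1-a-b)!\big)_{0\leq a,b<i}.\]
Here $d_i\neq0$, because $(i(n-i))!\,|d_i|$ counts the standard tableaux of an $i\times(n-i)$ rectangle. The exponent is strictly concave in $i$. So the non-zero roots of $D_j$ have the distinct sizes $r^{4i-2j-2}$. The exponents for $j$ and $j+1$ differ modulo $4$, so the pair is generic.

Now let $\lambda$ be a root of $D_j$. Let $q\neq0$ be a polynomial of degree less than $j$ in the kernel of $\lambda g'_j-g_j$. Regularity of the first point means that $\deg q=j-1$ for every such $\lambda$, and this holds because $D_{j-1}(\lambda)\neq0$. Regularity of the second means that $L'(q(q_j-q_j'))=L'(qq_j)$ is never zero. If it were zero, then $(\lambda L'-L)(qq_j)=0$, and so $D_{j+1}(\lambda)=0$.\qed

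Choose a generic pair with $g_n,g_n'\in G(\cO)$. On $\Gamma=1+t^{-1}M_n(\cO)$, define characters
\[\vartheta(1+Z)=\psi(\Tr\,J_nZ^\top),\qquad\vartheta'(1+Z)=\psi(\Tr\,J'_nZ^\top).\]
The {\it standard function} is $\Phi_v=\alpha_v\otimes\beta_v\otimes\phi_v\otimes\phi_v$, where for $k_1,k_2\in\Gamma$ and $u\in e_n+t^{-1}\cO^n$ we put
\[\alpha_v(k_1^\top g_nk_2)=\vartheta(k_1k_2),\quad\beta_v(k_1^\top g_n'k_2)=\vartheta'(k_1k_2)^{-1},\quad\phi_v(u)=\psi(\zeta_n\cdot u).\]
These functions vanish elsewhere, and they are well defined by (\ref{moment}). Call a packet on $Y_j$ {\it of type $j$} if its centre is $(g_j,g_j',e_j,e_j)$ and its frequency is
\begin{equation}\label{freq}
\Tr(J_j\,dg\,g^{-1})-\Tr(J'_j\,dg'g'^{-1})+\zeta_j\cdot(du_1+du_2).
\end{equation}
The standard function is of type $n$. Lemma \ref{vor} applies to packets of type $j$, by Lemma \ref{hankel}. By (\ref{moment}), the covector (\ref{freq}) vanishes along the orbit.

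We also need $\tilde\Phi(g,g',u_1,u_2)=\hat\Phi(g^{-\top},g'^{-\top},u_1,u_2)$. At $v$ it has the same shape as the standard function, with $(J_n,J_n',e_n)$ replaced by $(-J_n^\top,-J_n'^\top,-\zeta_n)$. Since $q_n-q_n'$ is a unit of $\cO[T]/(q_n)$, a fixed element of $G(\cO)$ restores the companion form. So a translate of $\tilde\Phi_v$ is a multiple of a standard function, with $T+1$ in place of $T-1$. Its Hankel matrices are fixed transforms of $g_n^{-1}$ and $g_n'^{-1}$. This correspondence is birational, so we can and do take the new pair generic as well.

Let $\cN$ be the upper unipotent subgroup of $G$, with its character $\psi(\sum n_{i,i+1})$.

\begin{lema}\label{howe}
Let $W$ be a function on $G(k)$ with $W(nx\gamma)=\psi(n)W(x)\vartheta(\gamma)$ for $n\in\cN(k)$ and $\gamma\in\Gamma$. If $W(x)\phi_v(x^\top e_n)\neq0$, then $x\in\cN(k)\Gamma$. The same holds for $(\psi^{-1},\vartheta'^{-1})$.
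\end{lema}
\pf Modifying $x$ by $\cN(k)$ and $\Gamma$, we may assume that $x=\diag(x',1)$. Compare the two transformation laws on the last column of $\cN\cap\Gamma$. This forces $x'^\top e_{n-1}\in e_{n-1}+t^{-1}\cO^{n-1}$. Repeat with the preceding columns.\qed

\head{Unfolding} For $\alpha\in C_c^\infty(G(\A))$, put $K_\alpha(x)=\sum_{\gamma\in G(F)}\alpha(x_1^\top\gamma x_2)$. Let $W_\alpha$ be its $\psi$-Whittaker coefficient in both variables. Define $W_\beta$ in the same way with $\psi^{-1}$.

\begin{prop}\label{unfold}
Let $\Phi=\alpha\otimes\beta\otimes\phi_1\otimes\phi_2$ be standard at $S$. For large $t$, whatever the other components are,
\[\Theta(\Phi)=\int_{(\cN(\A)\backslash G(\A))^2}W_\alpha(x)W_\beta(x)\,\phi_1(x_1^\top e_n)\phi_2(x_2^\top e_n)\,\nu^+(x)\,dx.\]
This integral equals the corresponding integral for $\tilde\Phi$ and $\mu_1^{-1},\mu_2^{-1}$.
\end{prop}
\pf {\it Descent.} Let $\Phi$ be any factorizable Schwartz function of type $n$ at $S$. Write $n(p)=\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)$, with blocks of sizes $n-1$ and $1$. Each orbit that meets the support has a representative $z$ with
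\[u_1=u_2=e_n,\qquad g=n(p_1)^\top\diag(\bar g,c)\,n(p_2),\qquad g'=\diag(\bar g',c').\]
So it is described by $c,c'\in F^\times$ and by the orbit of $\bar z=(\bar g,\bar g',p_1,p_2)\in Y_{n-1}^\vee$. The first $n-1$ rows of $gg'^{-1}$ form the matrix $(\bar g\bar g'^{-1},\ \bar gp_2/c')$. From this and its transposed analogue,
\[\Delta_i(z)=\pm c'^{\,1-n}\det(\bar g\bar g'^{-1})\,\Delta_i(\bar z).\]
The factor is the same for $i=1$ and $i=2$. Since $\mu_1\mu_2$ is trivial on $F^\times$, the points $z$ and $\bar z$ have the same weight.

Write $x_i=\diag(m_i,1)n(b_i)s_i$, where $s_i$ runs over the Iwasawa representatives for the cosets of the mirabolic subgroup. We obtain
\[\Theta(\Phi)=\sum_{c,c'}\Theta(\Phi_{c,c'}),\qquad\Phi_{c,c'}(\bar z)=|\det\bar g|\int\Phi(z\cdot n(b)s)\,\nu^+(s)\,db\,ds.\]
The invariant $u_2^\top g^{-1}u_1$ equals $1/c$. So $s^{\pm1}$, $b$ and $\bar z$ are polynomially bounded in terms of the argument of $\Phi$, and $\Phi_{c,c'}$ is a Schwartz function. At almost all places it is the characteristic function of the integral points.

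{\it The descended packet.} At $v\in S$, write $g=n(b_1)^\top\diag(\bar g,c)n(b_2)$. At the centre, $-b_1=-b_2$ is the vector of lower coefficients of $q_{n-1}$. A block computation there gives
\[\Tr(J_n\,dg\,g^{-1})=\Tr(J_{n-1}\,d\bar g\,\bar g^{-1})+e_{n-1}\cdot(db_1+db_2)+{\rm const}\cdot dc.\]
The same holds for $g'$, and $p_i=b_i-b_i'$. By Lemma \ref{packet}, using analytic representatives $s_i$ near $1$, the function $\Phi_{c,c'}$ is a packet in $(c,c',\bar z)$. In the variable $p_i$ it has centre $-\zeta_{n-1}$ and frequency $e_{n-1}$. So its inverse Fourier transform is of type $n-1$. Lemma \ref{vor} allows us to replace $\Phi_{c,c'}$ by this transform, uniformly in $c,c'$, and to descend again.

{\it The outcome.} The Fourier transform intertwines the actions twisted by $\nu^+$ and $\nu^-$. So each replacement takes the inverse Fourier transform of the integrand in $(p_1,p_2)$, for fixed $x$. For our product $\Phi$, the integral over $b$ is a convolution of the $\alpha$-term with the $\beta$-term. Its transform at $u_1=u_2=e_{n-1}$ is the product of their Fourier coefficients along the last column. After $n$ steps, $\Theta(\Phi)$ is the iterated sum, over rational diagonal matrices $a,a'$, of
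\[\int_{(\cN(\A)\backslash G(\A))^2}W_{\alpha,a}(x)W_{\beta,a'}(x)\,\phi_1(x_1^\top e_n)\phi_2(x_2^\top e_n)\,\nu^+(x)\,dx,\]
where
\[W_{\alpha,a}(x)=\int_{\cN(\A)^2}\alpha(x_1^\top n_1^\top an_2x_2)\,\psi(n_1n_2)^{-1}dn_1dn_2,\]
and similarly for $\beta$ with $\psi^{-1}$. Now $\sum_aW_{\alpha,a}$ is the contribution of the big Bruhat cell to $W_\alpha$. By Lemma \ref{howe}, we need only consider $x$ with $x_{i,v}\in\cN(F_v)\Gamma$. For these $x$ no other cell contributes, because the leading minors of $g_n$ and $g_n'$ are non-zero.

{\it Convergence.} The function $K_{|\alpha|}$ has moderate growth, with an exponent independent of $\alpha$. Apply this to the derivatives of $\alpha$, and use equivariance under $\cN$. It follows that $\sum_a|W_{\alpha,a}|$ is bounded by a gauge in each variable, as is usual for Whittaker functions. Hence everything converges absolutely after we insert a large power of $|\det x_1x_2|$. This insertion is harmless, since $|\det x_1x_2|$ stays in a compact subset of $\R_{>0}$ on the support. This proves the formula.

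{\it Duality.} Let $z\in Y_n^\vee$, and let $\tilde z\in Y_n$ be obtained by taking inverse transposes of $g,g'$. Then $\Delta_i(z)\Delta_i(\tilde z)$ does not depend on $i$. So $\Theta(\hat\Phi)$ is $\Theta(\tilde\Phi)$ formed with $\mu_1^{-1},\mu_2^{-1}$. Now use Lemma \ref{vor}, and apply the formula just proved to $\tilde\Phi$ and the contragredient of $\pi$.\qed

\begin{prop}\label{triple}
Let $\sigma_0$ be a unitary cuspidal representation of degree $n_0$ over $F$. There is a Hecke character $\eta$ such that $L(s,\pi'_F\times\sigma_0\times\tau_0\eta)$ is nice for every cuspidal $\tau_0$ of degree less than $2n_0$ that is unramified at $S$.
\end{prop}
\pf Take $t$ large in terms of $\sigma_0$ and of all degrees less than $2n_0$. Choose $\eta$ of finite order with $\eta_v(1+x)=\psi(-x)$ for $x\in t^{-1}\cO_v$ and $v\in S$. We may take $\tau_0$ unitary.

Let $n$ be the larger of the two degrees. Add characters $|\cdot|^{i\rho_j}$, with generic real $\rho_j$, to the representation of smaller degree. Then twist the second representation by $\eta$. This gives cuspidal or Eisenstein representations $\sigma,\tau$ of $G(\A)$, with non-zero Whittaker coefficients. After a shift in $s$, we may assume that $\sigma$ is trivial on the central subgroup $\R_{>0}$.

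{\it Isolating $(\sigma,\tau)$.} Take $\alpha,\beta$ finite under the maximal compact subgroup. Put $\alpha_s=\alpha|\det|^{-s}$, so that $K_\alpha=|\det x_1x_2|^sK_{\alpha_s}$. The function $K_{\alpha_s}$ is the usual automorphic kernel, evaluated at $(x_1^{-\top},x_2)$. So it has a spectral expansion whose terms lie in the spaces $\sigma\otimes\sigma$.

Let $I(s)$ be the integral of Proposition \ref{unfold} formed with the $\sigma$-term of $K_{\alpha_s}$, the $\tau$-term of $K_\beta$, and the factor $|\det x_1x_2|^s$. It converges for large ${\rm Re}\,s$. The kernels for $\tilde\Phi$ are the same kernels evaluated at $(x_1^{-\top},x_2^{-\top})$. The same two terms therefore give a dual integral $\tilde I(s)$, which converges for large $-{\rm Re}\,s$. For large $s_1$, Proposition \ref{unfold} says that
\begin{equation}\label{sep}
\int_{{\rm Re}\,s=s_1}I(s)\,ds-\int_{{\rm Re}\,s=-s_1}\tilde I(s)\,ds
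\end{equation}
has integral zero over the whole spectrum of pairs $(\sigma,\tau)$. This integral converges absolutely. Indeed, writing test functions as sums of convolutions and using Cauchy--Schwarz gives the same gauge bound as before.

Now convolve $\alpha$ and $\beta$ with unramified Hecke operators. For $\alpha$, correct each operator by a translation in $\R_{>0}$, so that its eigenvalue does not depend on $s$. These operators span a self-adjoint algebra that separates Satake parameters. The parameters determine the cuspidal data up to permutation (cf. [JS1]). By Stone--Weierstrass, (\ref{sep}) vanishes for almost all $(\sigma,\tau)$ in each spectral family. By continuity in the $\rho_j$, it vanishes for ours.

Translating $\alpha$ by $\R_{>0}$ inserts $x^s$ in both integrals, for any $x>0$. Their common value decreases rapidly as $x\to0$ and as $x\to\infty$. By Mellin inversion, $I$ and $\tilde I$ extend to the same entire function, bounded in strips.

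{\it Evaluating the integrals.} The function $I(s)$ is a finite sum of products of two Rankin--Selberg integrals, for $\sigma\times\tau\mu_1$ and $\sigma\times\tau\mu_2$. Their local theory (cf. [JPSS], [J2]) does not require the $\mu_i$ to be automorphic. Write $\Xi=\pi'_F\times\sigma\times\tau$. The local functional equations give
\[I(s)=e(s)L(\tfrac12+s,\Xi),\qquad\tilde I(s)=e(s)\,\varepsilon(\tfrac12+s,\Xi)L(\tfrac12-s,\Xi^\vee).\]
The signs occurring in them multiply to $1$, since $\mu_1\mu_2$ and the central characters of $\sigma,\tau$ are automorphic. The function $e$ is entire, and its product with the archimedean $L$-factor is tame.

Given $s_0$, we can choose the data outside $S$ so that their factors in $e(s_0)$ are non-zero. Let $v\in S$. A generic representation contains a $\vartheta$-eigenvector once $t$ is large in terms of its conductor. This is a translate of a Howe vector (cf. [Ro]), obtained by averaging the essential vector. Since $J_n'$ is conjugate to $1+J_n$ over $\cO$, the choice of $\eta$ shows likewise that $\tau_v$ contains a $\vartheta'^{-1}$-eigenvector.

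Whittaker functions are determined by their restriction to the mirabolic subgroup. By Lemma \ref{howe}, these two eigenspaces are therefore lines, and their Whittaker functions do not vanish at $1$. So $\alpha_v$ and $\beta_v$ act with rank one, and both local integrals at $v$ are non-zero constants. Thus we can arrange that $e(s_0)\neq0$.

Hence $L(s,\Xi)$ is entire, is a quotient of tame functions, and satisfies its functional equation. It is the required $L$-function times shifts by $i\rho_j$ of $L(s,\pi'_F\times\sigma_0\eta)$ or of $L(s,\pi'_F\times\tau_0\eta)$. By Proposition \ref{bc} and stability [JS2], these last are Rankin--Selberg $L$-functions of automorphic representations. Dividing by them gives the functional equation. There are no poles, since a pole cannot be cancelled by a zero for all generic $\rho_j$. Lemma \ref{growth} completes the proof.\qed

\noindent{\bf Proof of Theorem \ref{tensor}}: Let $K$ be totally imaginary. Proposition \ref{triple} and Theorem \ref{conv} give an automorphic representation with the right components outside $S$. Since $\pi$ is tempered, its partial Rankin--Selberg $L$-function with any unitary cuspidal representation converges absolutely for ${\rm Re}\,s>1$. By [JS1] its cuspidal support is unitary, so it is an isobaric sum as claimed.

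For general $K$, use the totally imaginary quadratic extensions $K_j$ over which $\sigma$ stays cuspidal. The isobaric representations over the $K_j$ agree over all composita $K_iK_j$, by strong multiplicity one. By [Ra1], an infinite family with this property descends: one unitary isobaric representation over $K$ lifts to all but finitely many of its members. Each finite place of $K$ splits in infinitely many $K_j$, and the theorem follows.\qed

\section{{\it Fase Final}}

Fix $K$. Comparing poles of Rankin--Selberg $L$-functions at $s=1$ gives, for unitary cuspidal $\sigma,\sigma'$:
\begin{equation}\label{recip}
\sigma'\mbox{ occurs in }\pi\boxtimes\sigma\quad\Longrightarrow\quad\omega\sigma\mbox{ occurs in }\pi\boxtimes\sigma'.
\end{equation}
Let $\Pi_0=1$, and let $\Pi_1$ be given by Proposition \ref{bc}. Suppose that $\Pi_0,\dots,\Pi_m$ are cuspidal and realize the symmetric powers at the finite places outside $S$. Then $\Pi_m$ occurs in $\pi\boxtimes\Pi_{m-1}$. By (\ref{recip}) we can write
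\[\pi\boxtimes\Pi_m=\omega\Pi_{m-1}\boxplus\Pi_{m+1},\]
and $\Pi_{m+1}$ realizes $\Sym^{m+1}$ at those places.

\head{Cuspidality} The representation $\Pi_2$ is cuspidal by [GJ], since $\Pi_1$ has no self-twist. Let $m\geq2$, and suppose that $\Pi_{m+1}$ is not cuspidal. By (\ref{recip}), each of its constituents has degree at least $(m+1)/2>1$. So each has degree less than $m+1=\deg\Pi_m$.

Suppose that $\sigma'$ occurs in $\pi\boxtimes\sigma$ and has smaller degree than $\sigma$. By (\ref{recip}), the constituents of $\pi\boxtimes\sigma'$ other than $\omega\sigma$ have smaller degree than $\sigma'$. Since $\omega$ has finite order, repeated tensoring with $\pi$, starting from $1$, produces only finitely many cuspidal representations. Almost all Satake parameters of $\Pi_1$ are then roots of unity of bounded order. This contradicts the Zariski density of the projective Galois image.

\head{The infinite places} Write $\varphi_w$ for the restriction to $K_w$ of $\Sym^m\rec(\pi_v)$. At an infinite place, $\varphi_w$ and $\rec(\Pi_{m,w})$ agree on $\C^\times$, where they are multiplicity free. They also have the same determinant, because the central character is determined by almost all its components. Hence they are isomorphic.

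\head{The places in $S$} For a virtual Artin representation $\rho$ over $\Q$, put
\[r(\rho)=\frac{L(s,\Sym^m\pi\otimes\rho)}{\varepsilon(s,\Sym^m\pi\otimes\rho)\,L(1-s,(\Sym^m\pi\otimes\rho)^\vee)},\]
with all factors defined through local parameters. This is multiplicative in $\rho$, and meromorphic by Brauer's theorem. If $\rho$ is induced from a character $\rho'$ over a field $K$, the functional equation of $\Pi_m\otimes\rho'$ gives
\begin{equation}\label{ratio}
r(\rho)=\prod_{w\in S}\frac{\gamma(s,\rec(\Pi_{m,w})\otimes\rho'_w)}{\gamma(s,\varphi_w\otimes\rho'_w)}.
\end{equation}
By [AC], the $\Pi_m$ over different fields are compatible at every place along cyclic extensions. So (\ref{ratio}) also holds for combinations $\rho'$ of characters induced through towers of cyclic extensions of $K$. In particular, it holds for virtual representations of nilpotent Galois groups.

By Brauer's theorem, the trivial character is an integral combination of characters induced from nilpotent subgroups. Multiply this identity by $\rho$. Then (\ref{ratio}) shows that $r(\rho)=1$ whenever $\rho$ restricts to zero on the decomposition groups at $S$. By [CNT], we also have $r(\rho)=1$ when $\rho$ is induced from a character over a totally real field.

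Given $v\in S$ and a finite extension $E/\Q_v$, there is a totally real field of degree $[E:\Q_v]$ with completion $E$ in which the other primes of $S$ split. Characters of this field can be prescribed at $S$. By Brauer's theorem over $\Q_v$, every $\rho$ therefore agrees at $S$ with a combination of inductions from totally real fields. Hence $r(\rho)=1$ for all $\rho$.

Fix $w\in S$, and twist by characters that are highly ramified at the other places of $S$. By (\ref{ratio}) and [JS2],
\begin{equation}\label{gam}
\gamma(s,\rec(\Pi_{m,w})\otimes\xi)=\gamma(s,\varphi_w\otimes\xi)
\end{equation}
whenever $\xi$ is a character or is induced from a character of a quadratic extension. This settles $m=1$ by [JL], Corollary 2.19, and then $m\leq3$ by [GJ] and [KS]. Next, compare the functional equations of the two sides of
\[L^S(s,\Pi_m\times\Pi_j\chi)=\prod_{i=0}^{\min(m,j)}L^S(s,\Pi_{m+j-2i}\otimes\omega^i\chi).\]
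This extends (\ref{gam}) to the twists $\xi$ of $\Sym^j\rec(\pi_v)|_{K_w}$ with $j\leq3$.

Every irreducible Weil group constituent of $\varphi_w^\vee$ is now among the allowed $\xi$. This is clear for reducible and dihedral parameters. In the remaining cases it follows from the character tables of the binary tetrahedral and octahedral groups.

Since $\Pi_{m,w}$ is unitary and generic, its exponents lie in $(-1/2,1/2)$. So, for unitary $\xi$, numerator and denominator do not cancel in (\ref{gam}), and the $L$-factors agree. An indecomposable summand $\xi^\vee\otimes{\rm Sp}_d$ of $\varphi_w$ gives a pole at $s=(1-d)/2$. By the bound on the exponents, only an isomorphic summand of $\rec(\Pi_{m,w})$ can give that pole. Thus $\rec(\Pi_{m,w})$ contains $\varphi_w$, and the dimensions are equal. This proves Theorem \ref{main}.\qed

\section{Elementary consequences}

\begin{coro}\label{artin}
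Let $\rho$ be any Artin representation over $\Q$, and let $m\geq1$. Then $L(s,\Sym^m\pi\otimes\rho)$ is meromorphic, satisfies the expected functional equation, and has no zeros or poles on ${\rm Re}\,s\geq1$. It is entire if $\rho$ is monomial.
\end{coro}
\pf If $\rho$ is induced from a character $\chi$ over $K$, this is the standard $L$-function of the cuspidal representation $\Pi_m\otimes\chi$. The general case follows from Brauer's theorem.\qed

\begin{coro}
Suppose that $f$ has trivial character, and let $K/\Q$ be any finite Galois extension. Then the pairs formed by the Satake class of $\pi_p$ and the Frobenius class at $p$ are equidistributed in the conjugacy classes of ${\rm SU}(2)\times{\rm Gal}(K/\Q)$.
\end{coro}
\pf The non-trivial irreducible representations of this group give either the $L$-functions of Corollary \ref{artin} or Artin $L$-functions of non-trivial irreducible representations. None has a zero or a pole on ${\rm Re}\,s\geq1$. The Wiener--Ikehara theorem and Weyl's criterion give the result.\qed

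\section{Bibliography}
\begin{flushleft}\small
{[AC]} Arthur, J., Clozel, L., {\it Simple algebras, base change, and the advanced theory of the trace formula}, Annals of Math. Studies {\bf 120} (1989)

{[BP]} Beuzart-Plessis, R., {\it A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. {\bf 170} (2021)

{[CNT]} Clozel, L., Newton, J., Thorne, J., {\it Non-abelian base change for symmetric power liftings of holomorphic modular forms}, arXiv:2312.01774

{[CKPS]} Cogdell, J., Kim, H., Piatetski-Shapiro, I., Shahidi, F., {\it On lifting from classical groups to $\GL_N$}, Publ. Math. IH\'ES {\bf 93} (2001)

{[CPS]} Cogdell, J., Piatetski-Shapiro, I., {\it Converse theorems for $\GL_n$}, Publ. Math. IH\'ES {\bf 79} (1994)

{[D1]} Dieulefait, L., {\it Langlands base change for $\GL(2)$}, Annals of Math. {\bf 176} (2012)

{[D2]} Dieulefait, L., {\it Automorphy of ${\rm Symm}^5(\GL(2))$ and base change}, J. Math. Pures Appl. {\bf 104} (2015)

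{[DG]} Dieulefait, L., Guill\'an-Rial, J., {\it Langlands base change for Hilbert modular forms over five real quadratic fields}, arXiv:2612.48876

{[GJ]} Gelbart, S., Jacquet, H., {\it A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'ENS {\bf 11} (1978)

{[He]} Heifetz, D., {\it $p$-adic oscillatory integrals and wave front sets}, Pacific J. Math. {\bf 116} (1985)

{[HM]} Hida, H., Maeda, Y., {\it Non-abelian base change for totally real fields}, Pacific J. Math. {\bf 181} (1997)

{[Ho]} H\"ormander, L., {\it The analysis of linear partial differential operators I}, 2nd ed., Springer (1990)

{[J1]} Jacquet, H., {\it Smooth transfer of Kloosterman integrals}, Duke Math. J. {\bf 120} (2003)

{[J2]} Jacquet, H., {\it Archimedean Rankin--Selberg integrals}, Contemp. Math. {\bf 489} (2009)

{[JL]} Jacquet, H., Langlands, R., {\it Automorphic forms on $\GL(2)$}, Lecture Notes in Math. {\bf 114} (1970)

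{[JPSS]} Jacquet, H., Piatetski-Shapiro, I., Shalika, J., {\it Rankin--Selberg convolutions}, Amer. J. Math. {\bf 105} (1983)

{[JR]} Jacquet, H., Rallis, S., {\it On the Gross--Prasad conjecture for unitary groups}, Clay Math. Proc. {\bf 13} (2011)

{[JS1]} Jacquet, H., Shalika, J., {\it On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. {\bf 103} (1981)

{[JS2]} Jacquet, H., Shalika, J., {\it A lemma on highly ramified $\varepsilon$-factors}, Math. Ann. {\bf 271} (1985)

{[KS]} Kim, H., Shahidi, F., {\it Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Annals of Math. {\bf 155} (2002)

{[L]} Langlands, R., {\it Base change for $\GL(2)$}, Annals of Math. Studies {\bf 96} (1980)

{[NT]} Newton, J., Thorne, J., {\it Symmetric power functoriality for holomorphic modular forms I, II}, Publ. Math. IH\'ES {\bf 134} (2021)

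{[Ra1]} Ramakrishnan, D., {\it A descent criterion for isobaric representations}, Appendix 1 to Kim, H., J. Amer. Math. Soc. {\bf 16} (2003)

{[Ra2]} Ramakrishnan, D., {\it Remarks on the symmetric powers of cusp forms on $\GL(2)$}, Contemp. Math. {\bf 488} (2009)

{[Ri]} Ribet, K., {\it Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. {\bf 601} (1977)

{[Ro]} Rodier, F., {\it Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. {\bf 466} (1975)

{[Z1]} Zhang, W., {\it Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Annals of Math. {\bf 180} (2014)

{[Z2]} Zhang, W., {\it Weil representation and arithmetic fundamental lemma}, Annals of Math. {\bf 193} (2021)
\end{flushleft}
\end{document}
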